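\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ad}{ad}

\title{Local energy tests and the area law\\ for stably gapped quantum lattice systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider quantum spin systems in any dimension, with bounded interactions of finite range and a unique ground state. We assume that the spectral gap is \emph{stable}: it survives when one weak perturbation is placed on each of any number of well separated cubes. We prove that the entanglement entropy of every region is then bounded by the size of its boundary times a power of the logarithm of its diameter, \emph{uniformly} in the volume. The Hamiltonian may be frustrated, it need not be close to a solvable model, and nothing is assumed about its restrictions to subsystems. The proof constructs an approximate ground-state projector from almost compatible tests of local energies.
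\end{abstract}

\section{Introduction: Models and Results}

A gapped Hamiltonian describes a phase of matter only if its gap survives small perturbations. Stability theorems, such as that of Fr\"ohlich and Pizzo \cite{FP} for quantum chains and those of \cite{BHM}, \cite{MZ} for frustration-free systems, establish this property near models whose ground states are already understood. In this paper we take stability as the hypothesis and ask what it forces on the ground state. We show that, in every dimension, it forces the area law for the entanglement entropy, up to a polylogarithmic factor.

The area law is conjectured to follow from the gap alone. This was proved for chains by Hastings \cite{H1}; see also \cite{ALV}, \cite{AKLV}. In two dimensions, an almost linear bound for frustration-free systems with a local gap is due to Anshu, Arad and Gosset \cite{AAG}, and a proof of the full conjecture is given in the recent preprint \cite{O}. In three or more dimensions, the general results known to us need further information of one of the following kinds: a bound on the number of low-energy states or on the specific heat \cite{H2}, \cite{Ma}, \cite{BC}; local indistinguishability of frustration-free ground states \cite{MZ}; compatibility of the ground states of growing subsystems \cite{C}; or a gapped path to a state that already obeys the area law \cite{VMV}. We assume none of these. We use the framework of approximate ground-state projectors of \cite{ALV}, \cite{AKLV}, and the positive energy densities of \cite{Ki}, \cite{O}. What is new is the construction of the projector.

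\subsection{A family of quantum lattice systems}

Let $\Lambda\subset\ZZ^d$ be a finite box, and attach a copy of $\mathbb C^M$ to each of its sites. Distances are measured in the maximum norm, and $B(x,u)$ is the ball in $\Lambda$ with centre $x$ and radius $u$. The Hamiltonian is
\begin{equation}\label{ham}
H=\sum_{x\in\Lambda}h_x-E_\Lambda,\qquad h_x=h_x^*,\qquad \|h_x\|\le1,
\end{equation}
where $h_x$ is supported in $B(x,R)$, $R\geq 1$, and $E_\Lambda$ is chosen so that the lowest eigenvalue of $H$ is $0$. We fix constants $\Delta,\eps_0\in(0,1]$, $s_0\ge1$ and
\begin{equation}\label{alpha}
0\le\alpha<\frac1{d+2}.
\end{equation}

\begin{defn}\label{stable}
The Hamiltonian $H$ is \emph{stably gapped} if the following holds. Let $I_1,I_2,\dots$ be cubes of a common side $s\ge s_0$, at mutual distances at least $s$. Let $V_i$ be self-adjoint and supported in $I_i\cap\Lambda$, with $\|V_i\|\le\eps_0s^{-\alpha}$. Then the two lowest eigenvalues of $H+\sum_iV_i$, counted with multiplicity, differ by at least $\Delta$.
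\end{defn}

These perturbations have norm at most $\eps_0s^{-\alpha}$ per cube, not per site. For $\alpha=0$, the definition says that the gap tolerates weak on-site terms, with a threshold that does not deteriorate when the spins of a cube are merged into one site. It is suggested by \cite{FP}, where the admissible coupling does not depend on the dimension of the on-site space. Examples are given in Sect.~\ref{examples}.

\subsection{Main result}

Let $\Omega$ be the normalized ground state of $H$. For $A\subset\Lambda$, let $S(A)$ be the von Neumann entropy of its restriction to $A$, and let $\partial A$ be the set of sites of $A$ at distance $1$ from $\Lambda\setminus A$. The following result is proved in Sect.~\ref{schedule} (Theorem \ref{final}).

\begin{main}
Let $d\ge1$. There are constants $\gamma=\gamma(d,\alpha)$ and $C=C(d,M,R,\Delta,\eps_0,s_0,\alpha)$ such that, for every box $\Lambda$, every stably gapped Hamiltonian \eqref{ham} and every $A\subset\Lambda$, with $D:=\diam A$,
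\begin{enumerate}
\item[(i)] $S(A)\le C\,|\partial A|\,\log^\gamma(2+D)$; and
\item[(ii)] $\Omega$ is within distance $\exp(-\log^5(2+D))$ of a unit vector whose Schmidt rank between $A$ and $\Lambda\setminus A$ is at most $\exp\big(C\,|\partial A|\,\log^\gamma(2+D)\big)$.
\end{enumerate}
\end{main}

\begin{rem}
The bound (i) does not involve $\Lambda$. It therefore holds in every thermodynamic limit of such ground states, and these limits have zero entropy density. By \cite{VMV}, it extends along smooth, uniformly gapped paths of finite-range Hamiltonians. Thus a single stably gapped member suffices for a whole phase.
\end{rem}

\begin{rem}
The theorem does not settle the conjecture that the gap alone implies the area law for $d\ge3$. A gap need not be stable, as the Ising ferromagnet with a field on one site shows. We also do not claim that Definition \ref{stable} follows from stability under perturbations of a fixed range, and we do not remove the logarithms. On the other hand, for a given $A$, the proof uses stability for only one value of $s$, a power of $\log(2+D)$, and only through inequality \eqref{coercive} below.
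\end{rem}

Let $P:=|\Omega\rangle\langle\Omega|$. We shall find, for a number $k$ slightly larger than $|\partial A|$, an operator close to $P$ whose second singular value is of order $e^{-k}$ and whose Schmidt rank is at most $e^{k/10}$. As in \cite{AKLV}, its leading singular vector is only close to $\Omega$. This freedom matters: Kuwahara \cite{Ku} has shown that $P$ itself cannot in general be approximated to accuracy $e^{-k}$ with so small a rank.

In Sect.~\ref{tests} we introduce tests which check that the energy of a block lies below a threshold, and we show that one sweep of tests approximates $P$. In Sect.~\ref{schedule} we compose about $k$ sweeps with varying thresholds. A lenient test is almost never triggered after a strict one has been passed, and this keeps the Schmidt rank of the product small. Sect.~\ref{examples} contains examples, and Appendix \ref{app} contains the locality estimates.

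\medskip\noindent{\bf Notation}

\smallskip\noindent
1) $C$ and $c$ denote positive constants that depend only on $d,M,R,\Delta,\eps_0,s_0,\alpha$ and may change from line to line. For operators, $O(\cdot)$ refers to the norm.

\smallskip\noindent
2) $P^\perp:=1-P$ and $\ad_X(Y):=[X,Y]$. Spectral projections are written as $\one(X>E)$.

\smallskip\noindent
3) The Schmidt rank of a vector or an operator is the least number of tensor products of which it is a sum. Unless stated otherwise, it refers to $A$ and $\Lambda\setminus A$.

\section{\emph{Local} tests based on slow energy densities}\label{tests}

We fix $A$ with $\emptyset\ne A\ne\Lambda$ and put
\[
L:=L_0+\lceil\log(2+D)\rceil .
\]
The integer $L_0$ depends only on the constants listed in the Notation. All estimates below are asserted for $L_0$ sufficiently large.

\subsection{Block energies: Definitions and formal aspects}

The construction uses the following parameters:
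\begin{equation}\label{param}
\begin{gathered}
q=L^3,\qquad Z=L^5,\qquad p=L^6,\qquad \nu=e^{-L^2},\qquad \delta=e^{-L^8},\\
\ell=10L^\beta,\qquad \eps=\frac{\ell^{-\alpha}}{L},\qquad \sigma=\frac{\eps}{Z},\qquad \omega=\frac{\sigma}{2p},\qquad \tau=\frac{Lp}{\omega},\\
w=L^{17},\qquad r=\lceil w^{d+2}\tau\rceil,\qquad \xi=\frac{\ell}{10L^2},\qquad U=\ell^{\,d+2}.
\end{gathered}
\end{equation}
Here $\ell$ is the side of the smallest blocks, $\eps$ is the largest energy threshold, $\sigma$ is the resolution of a test, and $U$ is the width of a collar around $\partial A$. Both $r$ and $\omega^{-1}$ are at most $\ell^\alpha$ times a power of $L$ that depends only on $d$. By \eqref{alpha}, we can therefore fix an integer $\beta=\beta(d,\alpha)$ such that
\begin{equation}\label{scale}
\frac{p^2\,r^{d+1}}{\xi}\le\frac{\omega}{L}.
\end{equation}
In particular, $p^2r\le\xi$. We also put
\[
D_*:=40(D+U),\qquad \Lambda_*:=\{x\in\Lambda:\dist(x,A)\le D_*\},\qquad N:=(3D_*)^d .
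\]
At most $N$ points of $\ZZ^d$ lie within distance $D_*$ of $A$, and $N\le e^{CL}$.

We first replace the terms $h_x$ by positive operators that almost annihilate $\Omega$ and evolve slowly under the dynamics generated by their sum.

\begin{lem}\label{densities}
There are operators $0\le a_x\le1$, $x\in\Lambda$, with the following properties.
\begin{enumerate}
\item[(a)] If $x\in\Lambda_*$, then $a_x$ is supported in $B(x,r)$. Otherwise it is supported at distance at least $D_*/2$ from $A$.
\item[(b)] $\sum_xa_x\ge cH-\sqrt\delta$ and $\sum_x\langle\Omega,a_x\Omega\rangle\le\sqrt\delta$.
\item[(c)] For $x\in\Lambda_*$ and $0\le j\le p+1$ there are operators $a_{x,j}$ supported in $B(x,r)$, with $\|a_{x,j}\|\le1$ and $a_{x,0}=a_x$, such that
\[
\Big[\sum_{y\in\Lambda_*}a_y\,,\,a_{x,j}\Big]=\tau^{-1}a_{x,j+1}+O(\sqrt\delta)\qquad(j\le p).
\]
\end{enumerate}
\end{lem}

The proof is in Appendix \ref{app}. For a nonempty set $b\subset\ZZ^d$ we define a weight and an energy by
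\begin{equation}\label{G}
\varphi_b(x):=\max\big\{e^{-\dist(x,b)/\xi}-\nu,\,0\big\},\qquad G_b:=\sum_{x\in\Lambda}\varphi_b(x)\,a_x\ \ge0 .
\end{equation}
The weight is at least $1/2$ on $b$, and it vanishes at distance $\ell/10$ from $b$ and beyond. We call $b$ \emph{near} if all its points are within distance $D_*/4$ of $A$. In that case $\|G_b\|\le N$, and $G_b$ is supported in
\[
b^+:=\{x\in\Lambda:\dist(x,b)\le\ell/5\}.
\]

Next we partition $\ZZ^d$ into blocks which are small close to $\partial A$ and grow away from it. Let
\[
\Gamma:=\{x\in\ZZ^d:\dist(x,\partial A)\le U+1\}.
\]
Consider the nested grids of cubes of side $2^i\ell$, $i\ge0$. The cubes of side $\ell$ are called \emph{cells}. A cube of these grids is \emph{good} if it is a cell or if its side is at most its distance from $\Gamma$. The maximal good cubes partition $\ZZ^d$. Let $s_*$ be the least number of the form $2^i\ell$ with $s_*\ge D+U$. The maximal good cubes of side at most $s_*$ are the \emph{inner blocks}. The union of all the others is a single \emph{outer block} $b_\infty$. Two blocks are \emph{adjacent} if their distance is $1$.

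\begin{lem}\label{geometry}
\begin{enumerate}
\item[(a)] The inner blocks are near, and there are at most $N$ blocks.
\item[(b)] For every block $b$, $G_b$ is supported in $b^+$. If two distinct blocks are not adjacent, their sets $b^+$ are disjoint. The set $b_\infty^+$ contains no site within distance $U$ of $A$.
\item[(c)] Every block is adjacent to at most $C$ others. The blocks can be coloured with $C$ colours so that each block is equal or adjacent to at most one block of any given colour.
\end{enumerate}
\end{lem}

\begin{proof}
The parent of a maximal good cube of side $s$ is not good. Hence every point of the cube is at distance less than $4s$ from $\Gamma$. Since $s_*<2(D+U)$, this gives (a).

By (a), the operators $a_x$ with $x\notin\Lambda_*$ are supported in $b_\infty$. This gives the first claim of (b) for $b_\infty$ as well. Blocks are unions of cells, so non-adjacent blocks are more than $\ell$ apart. The outer block is at distance at least $2s_*$ from $\partial A$, whereas sites within distance $U$ of $A$ are within distance $s_*$ of $\partial A$. This proves (b).

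If two maximal good cubes of sides $s<s'$ are at distance $1$, the larger one is within distance $4s$ of $\Gamma$, so $s'\le4s$. This bounds the number of neighbours of an inner block. The neighbours of $b_\infty$ have side at least $s_*/2$ and lie in a cube of side $22s_*$, so their number is bounded too. A greedy colouring now gives (c).
\end{proof}

\subsection{Tests associated with a block}

For $E\in[0,\eps]$, let $\chi_E$ be the indicator function of $[-E-\sigma/2,E+\sigma/2]$, convolved $p$ times with the uniform probability density on $[-\omega,\omega]$. Then $0\le\chi_E\le1$, $\chi_E=1$ on $[0,E]$, and $\chi_E=0$ on $[E+\sigma,\infty)$.

The energies of adjacent blocks do not commute. The next lemma, proved in Appendix \ref{app}, says that testing one of them nevertheless raises the other by at most $\sigma$, up to a very small error.

\begin{lem}\label{window}
Let $b,b'\subset\ZZ^d$, and assume that one of them is near or that $b=b'$. Then, for $E,E'\in[0,\eps]$,
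\begin{equation}\label{leak}
\big\|\one(G_b>E+\sigma)\;\chi_{E'}(G_{b'})\;\one(G_b\le E)\big\|\le e^{-p/2}.
\end{equation}
\end{lem}

The same bound then holds with $1-\chi_{E'}$ in place of $\chi_{E'}$. We now fix the integers
\begin{equation}\label{mk}
m:=|\partial A|\,U^d,\qquad k:=\frac{mU}{2\ell}=\frac{m\,\ell^{\,d+1}}2,\qquad T=2^J\ \text{ with }\ k\le T<2k .
\end{equation}
Note that $T\le e^{CL}$ and $J\le CL$. For $0\le j\le J$, the \emph{test of level $j$} on the block $b$ and the \emph{sweep of level $j$} are
\begin{equation}\label{sweep}
\chi_{b,j}:=\chi_{E_j}(G_b),\quad E_j:=(J+1-j)\,q\,\sigma,\qquad\text{and}\qquad F_j:=\prod_b\chi_{b,j}.
\end{equation}
The product runs over all blocks in a fixed order, with $b_\infty$ acting last. A higher level means a stricter test, and all thresholds satisfy $\sigma\le E_j\le C\eps/L$.

\subsection{A sweep selects the ground state: Main argument}

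After a sweep, every block has energy at most $\eps$. This alone does not make the total energy small, because there are many blocks. Stability supplies what is missing: the number of excited blocks is controlled by the energy.

\begin{lem}\label{coer}
Let $I_i$ be cubes as in Definition \ref{stable}. Let $Q_i$ be orthogonal projections supported in $I_i\cap\Lambda$, with $\eta:=\sum_i\|Q_i\Omega\|\le\Delta/5$. Then
\begin{equation}\label{coercive}
\eps_0s^{-\alpha}\sum_iQ_i\le H+2\eta .
\end{equation}
\end{lem}

\begin{proof}
Put $Q=\sum_iQ_i$, so that $\|Q-P^\perp QP^\perp\|\le2\eta$. For $0\le\theta\le\eps_0s^{-\alpha}$, the two lowest eigenvalues of $H-\theta Q$ differ by at least $\Delta$. Those of $H_\theta:=H-\theta P^\perp QP^\perp$ therefore differ by at least $\Delta-4\eta>0$. Now $H_\theta\Omega=0$. The lowest eigenvalue of $H_\theta$ on $\Omega^\perp$ is continuous in $\theta$ and positive at $\theta=0$. It cannot vanish, since the lowest eigenvalue of $H_\theta$ would then be degenerate. Hence $H_\theta\ge0$ for $\theta=\eps_0s^{-\alpha}$, which implies \eqref{coercive}.
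\end{proof}

\begin{thm}\label{onesweep}
For $0\le j\le J$, we have $\|F_j-P\|\le e^{-p/5}$.
\end{thm}

\begin{proof}
Let $\psi=F_jv$ with $\|v\|=1$.

\smallskip\noindent\emph{Energy of the blocks.} Just after the test on $b$, the vector lies in the range of $\one(G_b\le E_j+\sigma)$. At most $C$ of the later tests fail to commute with $G_b$. Applying Lemma \ref{window} to each of them, we find
\begin{equation}\label{quietb}
\|\one(G_b>\eps/4)\psi\|\le Ce^{-p/2}.
\end{equation}
For $b=b_\infty$, which is tested last, the left side vanishes.

\smallskip\noindent\emph{Energy of the cells.} Let $I$ be a cell contained in an inner block $b$. Then $G_I\le G_b$ by \eqref{G}. Put $y:=(1-\chi_{\eps/2}(G_I))\,\one(G_b\le\eps/4)\psi$. Lemma \ref{window} gives
\[
\frac\eps2\|y\|^2\le\langle y,G_Iy\rangle\le\langle y,G_by\rangle\le\Big(\frac\eps4+\sigma\Big)\|y\|^2+Ne^{-p},
\]
so $\|y\|^2\le8Ne^{-p}/\eps$. Since $\chi_{\eps/2}$ vanishes on $(\eps,\infty)$, this and \eqref{quietb} yield
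\begin{equation}\label{quietI}
\|\one(G_I>\eps)\psi\|\le e^{-p/3}.
\end{equation}

\smallskip\noindent\emph{Total energy.} Let $I$ now range over $b_\infty$ and the cells contained in inner blocks. These sets partition $\ZZ^d$, and there are at most $N$ of them. Put $Q_I:=\one(G_I>e^{-p})$. By \eqref{quietI} for the cells, and by the vanishing of \eqref{quietb} for $b_\infty$,
\begin{equation}\label{GQ}
\langle\psi,G_I\psi\rangle\le\eps\,\langle\psi,Q_I\psi\rangle+2Ne^{-2p/3}.
\end{equation}
Lemma \ref{densities}(b) gives $\|Q_I\Omega\|^2\le e^p\sqrt\delta$, so $\sum_I\|Q_I\Omega\|\le e^{-p}$. For a cell $I$, the projection $Q_I$ is supported in the concentric cube of side $3\ell$. These cubes split into $6^d$ families to which Lemma \ref{coer} applies, with $s=3\ell$. For the outer block we use the gap:
\[
Q_{b_\infty}\le2P^\perp+2\|Q_{b_\infty}\Omega\|^2\le2H/\Delta+2e^{-p}.
\]
Altogether, $\sum_IQ_I\le C\ell^\alpha(H+e^{-p})$. On the other hand, $2\sum_IG_I\ge\sum_xa_x\ge cH-\sqrt\delta$. Summing \eqref{GQ}, we obtain
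\[
c\,\langle\psi,H\psi\rangle\le C\eps\ell^\alpha\,\langle\psi,H\psi\rangle+CN^2e^{-2p/3}.
\]
Since $\eps\ell^\alpha=1/L$, it follows that $\langle\psi,H\psi\rangle\le e^{-p/2}$. Thus $\|P^\perp F_j\|\le\Delta^{-1/2}e^{-p/4}$.

Finally, $(1-\chi_{b,j})^2\le G_b/\sigma$, and so
\[
\|PF_j-P\|=\|F_j^*\Omega-\Omega\|\le\sum_b\|(1-\chi_{b,j})\Omega\|\le N(\sqrt\delta/\sigma)^{1/2}\le e^{-p}.\qedhere
\]
\end{proof}

\section{A schedule of sweeps, and control of the Schmidt rank}\label{schedule}

A product of $T$ sweeps has a second singular value that is exponentially small in $T$. The obvious bound on the logarithm of its Schmidt rank, however, exceeds $T|\partial A|$. We now choose the levels so that, up to an exponentially small error, only about $k$ individual tests take part after the first sweep.

\subsection{The schedule and its expansion}

\begin{defn}
Put $j(0):=J$. For $1\le t<T$, let $2^{j(t)}$ be the largest power of $2$ dividing $t$. Define
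\[
\Pi:=F_{j(T-1)}\cdots F_{j(1)}F_{j(0)}.
\]
An \emph{event} is a pair $(b,t)$, with $b$ a block and $0\le t<T$. It labels the factor $\chi_{b,j(t)}$ of $\Pi$, and its level is $j(t)$. For $t\ge1$, the \emph{predecessor} of $(b,t)$ is $(b,t-2^{j(t)})$, which has a strictly higher level.

A set $\cE$ of events with $t\ge1$ is \emph{admissible} if it contains no predecessor of any of its elements. For such a set, $\Pi_\cE$ is obtained from $\Pi$ by replacing the factor labelled $(b,t)$ with
\begin{enumerate}
\item[a)] $1-\chi_{b,j(t)}$, if $(b,t)\in\cE$;
\item[b)] $\chi_{b,j(t)}$, if $t=0$ or if $(b,t)$ is the predecessor of an element of $\cE$;
\item[c)] the identity, in all other cases.
\end{enumerate}
\end{defn}

We have the exact identity
\begin{equation}\label{expansion}
\Pi=\sum_{\cE\ \rm admissible}(-1)^{|\cE|}\,\Pi_\cE .
\end{equation}
To see this, go through the events with $t\ge1$ in order of decreasing $t$. If the current event is the predecessor of one that has already been selected, leave its factor alone. Otherwise write $\chi=1-(1-\chi)$, and select the event in the second term. Each admissible set arises exactly once.

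To estimate $\Pi_\cE$ we use the exponential weights
\[
W_b:=e^{z_b},\qquad z_b:=\min\{\lfloor G_b/\sigma\rfloor,\,Z\}.
\]

\begin{lem}\label{weights}
Let $b,b'$ be blocks, and let $X$ be $\chi_{b',j}$ or $1-\chi_{b',j}$. Then $\|W_bXW_b^{-1}\|\le13$. Moreover, for $j'>j$,
\begin{equation}\label{gain}
\big\|(1-\chi_{b,j})W_b^{-1}\big\|\cdot\big\|W_b\,\chi_{b,j'}\big\|\le e^{1-q}.
\end{equation}
\end{lem}

\begin{proof}
Put $X_h:=\sum_i\one(z_b=i+h)\,X\,\one(z_b=i)$, so that $W_bXW_b^{-1}=\sum_{|h|\le Z}e^hX_h$. The norm of $X_h$ is the largest norm of its summands. It is at most $1$, and by Lemma \ref{window} it is at most $e^{-p/2}$ if $h\ge3$. Hence
\[
\|W_bXW_b^{-1}\|\le\sum_{h\le2}e^h+Ze^{Z-p/2}\le13 .
\]
On the range of $1-\chi_{b,j}$ we have $z_b\ge(J+1-j)q$. On the range of $\chi_{b,j'}$ we have $z_b\le(J-j)q+1$. This gives \eqref{gain}.
\end{proof}

\begin{thm}\label{norms}
Every admissible set satisfies $\|\Pi_\cE\|\le e^{-cL^2|\cE|}$. Consequently,
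\begin{equation}\label{tail}
\sum_{|\cE|>k}\|\Pi_\cE\|\le e^{-k}.
\end{equation}
\end{thm}

\begin{proof}
There are at most $C$ colours and $CL$ levels. Choose a colour and a level $j$ such that the set $\cE'$ of events in $\cE$ with this colour and this level satisfies $|\cE'|\ge c|\cE|/L$.

For each $(b,t)\in\cE'$, declare the block $b$ \emph{open} from just after the factor of the predecessor of $(b,t)$ until just before the factor of $(b,t)$. For a fixed $b$ these periods are disjoint, because they lie in distinct time intervals of the form $[2^{j+1}i,\,2^{j+1}i+2^j]$. Between any two consecutive factors of $\Pi_\cE$ insert $W^{-1}W$, where $W$ is the product of the $W_b$ over the blocks open at that point.

By Lemma \ref{geometry}, the weights of the chosen colour commute with each other, and each factor of $\Pi_\cE$ commutes with all but at most one of them. Therefore $\|\Pi_\cE\|$ is bounded by the product of the following numbers.
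\begin{itemize}
\item Each event of $\cE'$, together with its predecessor, contributes at most $e^{1-q}$, by \eqref{gain}.
\item Any other factor which is not the identity, and whose block is open or adjacent to an open block, contributes at most $13$. There are at most $2|\cE|$ such factors with $t\ge1$, and at most $C|\cE'|$ with $t=0$.
\item Every remaining factor contributes at most $1$.
\end{itemize}
Thus $\|\Pi_\cE\|\le\exp\big(C|\cE|-c(q-1)|\cE|/L\big)$. This is the first claim, since $q=L^3$. There are at most $(NT)^h\le e^{CLh}$ sets of $h$ events, and \eqref{tail} follows.
\end{proof}

\subsection{Control of the Schmidt rank -- proof of the area law}

As in \cite{ALV}, \cite{AKLV}, we assign each term of \eqref{expansion} to a cut that it rarely crosses.

\begin{thm}\label{rank}
There is an operator $\widetilde\Pi$ of Schmidt rank at most $e^{k/10}$ with $\|\Pi-\widetilde\Pi\|\le e^{-k}$.
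\end{thm}

\begin{proof}
For $1\le u\le U$, let $A_u:=\{x\in\Lambda:\dist(x,A)\le u\}$. A block $b$ \emph{crosses the cut $u$} if $b^+$ meets both $A_u$ and $\Lambda\setminus A_u$. By Lemma \ref{geometry}(b), the outer block crosses no cut.

Since $\Lambda$ is a box, $\dist(y,A)=\dist(y,\partial A)$ for $y\in\Lambda\setminus A$. If an inner block $b$ crosses the cut $u$, the box $b^+$ contains a site at distance $u+1$ from $A$, and this site belongs to $\Gamma$. Hence $\dist(b,\Gamma)\le\ell/5$, and $b$ is a cell. It follows that $|b^+|\le(2\ell)^d$ and that $b$ crosses at most $2\ell$ cuts. Also, $|A_u\setminus A|$ and the number of blocks crossing the cut $u$ are both at most $C|\Gamma|\le Cm$.

Let $\cE_u$ be the set of events in $\cE$ whose block crosses the cut $u$. Define $\widetilde\Pi$ by keeping in \eqref{expansion} those $\cE$ for which $|\cE_u|\le m$ for some $u$. A discarded set satisfies
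\[
2\ell\,|\cE|\ge\sum_{u=1}^U|\cE_u|>mU,
\]
that is, $|\cE|>k$. So \eqref{tail} gives the error bound.

Group the retained sets according to the least $u$ with $|\cE_u|\le m$, and according to the set $\cE_u$. There are at most $U(NT+1)^m\le e^{CLm}$ groups. Fix one of them. A block that does not cross the cut $u$ is either \emph{outside}, meaning $b^+\cap A_u=\emptyset$, or \emph{inside}. Admissibility is a separate condition for each block, and the factors of $\Pi_\cE$ on a block depend only on the events of $\cE$ on that block. The conditions $|\cE_{u'}|>m$ for $u'<u$ involve no outside block. Hence, within the group, the inside events and the outside events are summed independently.

The factors on the crossing blocks are the same for all members of the group, and at most $2m+Cm$ of them differ from the identity. Write each of these as a sum of at most $M^{2(2\ell)^d}$ tensor products across the cut $u$. For each choice of summands, the sum over the group is a single tensor product across that cut. Its Schmidt rank with respect to $A$ is at most $M^{2|A_u\setminus A|}\le e^{Cm}$. In total, $\widetilde\Pi$ has Schmidt rank at most $e^{Cm\ell^d}$, which is at most $e^{k/10}$ by \eqref{mk}.
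\end{proof}

\begin{thm}\label{final}
The vector $\Omega$ is within distance $e^{-p/6}$ of a unit vector of Schmidt rank at most $e^{k/5}$, and $S(A)\le k$. In particular, the Theorem of Sect.~1.2 holds with $\gamma=\beta(d^2+3d+1)$.
\end{thm}

\begin{proof}
Let $\mathsf s_1(X)\ge\mathsf s_2(X)$ be the two largest singular values of $X$. Their product is the norm of $X\wedge X$, so it is submultiplicative. The sweeps are contractions, and $\mathsf s_2(F_j)\le e^{-p/5}$ by Theorem \ref{onesweep}. Hence
\[
\|\Pi-P\|\le Te^{-p/5},\qquad \mathsf s_1(\Pi)\,\mathsf s_2(\Pi)\le e^{-Tp/5}.
\]
It follows that $\mathsf s_2(\Pi)\le e^{-k}$. Since $k\ge p$, Theorem \ref{rank} gives $\|\widetilde\Pi-P\|\le2Te^{-p/5}$ and $\mathsf s_2(\widetilde\Pi)\le2e^{-k}$.

The positive operator $Y:=\widetilde\Pi\widetilde\Pi^*/\|\widetilde\Pi\|^2$ has Schmidt rank at most $e^{k/5}$. It has a unit eigenvector $\Psi$ with eigenvalue $1$, and its other eigenvalues are at most $e^{-k}$. Since $\|Y-P\|\le CTe^{-p/5}$, we can choose the phase of $\Psi$ so that $\|\Psi-\Omega\|\le CTe^{-p/5}$.

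We now use the bootstrap argument of \cite{ALV}. Let $\mu>0$ be the largest overlap of $\Psi$ with a unit product vector, and let $\Theta$ be such a vector with $\langle\Psi,\Theta\rangle=\mu$. Then $\|Y\Theta-\mu\Psi\|\le e^{-k}$. The Schmidt decomposition of $Y\Theta$ has at most $e^{k/5}$ terms, so the Cauchy--Schwarz inequality gives
\[
\mu=\langle\Psi,Y\Theta\rangle\le\mu\,e^{k/10}\,\|Y\Theta\|\le\mu\,e^{k/10}(\mu+e^{-k}).
\]
Thus $\mu\ge\frac12e^{-k/10}$, and $\|\mu^{-1}Y\Theta-\Psi\|\le2e^{-9k/10}$. The vector $Y\Theta/\|Y\Theta\|$ is therefore within distance $e^{-p/6}$ of $\Omega$.

The entropies of two states on $\mathbb C^n$ at trace distance $\vartheta$ differ by at most $\vartheta\log n+\log2$; see \cite{Au}. Since $|A|\le N$, we conclude that
\[
S(A)\le k/5+e^{-p/6}N\log M+\log2\le k .
\]
Finally, $k=\frac12|\partial A|\,\ell^{\,d^2+3d+1}$, $\ell=10L^\beta$ and $L\le C\log(2+D)$.
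\end{proof}

\section{Examples of stably gapped systems}\label{examples}

The area law is already known for the two classes below. We include them to show that Definition \ref{stable} allows frustration and topological order.

\smallskip\noindent\emph{Weakly coupled chains.} Consider a chain with on-site Hamiltonians of gap at least $1$ above a simple ground state, and with bounded finite-range interactions multiplied by a coupling constant. By \cite{FP}, for small coupling the ground state is unique and the gap is at least $1/2$. The proof there uses only the on-site gaps and the norms and range of the interactions. It therefore allows sites of different dimensions, and its threshold does not depend on them.

Now merge each interval $I_i$ into one site. Its on-site Hamiltonian is the chain Hamiltonian on $I_i$ plus $V_i$, and it has gap at least $1/4$ if $\|V_i\|\le1/8$. The remaining interactions are still weak and of bounded range. A second application of \cite{FP} shows that, for small coupling, the chain is stably gapped with $\alpha=0$.

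\smallskip\noindent\emph{Commuting projections.} Let the $h_x$ be commuting projections whose common kernel is $\mathbb C\Omega$. For a cube $I$ of side $s\ge s_0\ge10R$, let $P_I$ be the product of the $1-h_x$ over all $x$ within distance $s/3$ of $I$. Assume local topological order, in the spirit of \cite{BHM}: $P_IXP_I$ is a multiple of $P_I$ whenever $X$ is supported within distance $2R$ of $I$. We claim that $H$ is stably gapped with $\alpha=0$, $\eps_0=1/10$ and $\Delta=1/2$.

Let $H_i$ be the sum of the $h_x$ for which $B(x,R)$ meets $I_i$. The operators $H_i+V_i$ and the remaining $h_x$ all commute. Let $P_i$ be the spectral projection of $H_i+V_i$ for $[-\eps_0,\eps_0]$; the rest of its spectrum lies in $[1-\eps_0,\infty)$. By continuity in the $V_i$, the conditions $P_i=1$, together with $h_x=0$ for the remaining terms, define a subspace of dimension one.

The projection $P_i$ is at distance less than $1$ from the projection onto $\ker H_i$. It therefore maps the range of $P_{I_i}$ onto the subspace where $P_i=1$ and the remaining terms within distance $s/3$ of $I_i$ vanish. Local topological order, applied to $P_i$ and to $P_i(H_i+V_i)$, shows that $H_i+V_i$ is a scalar on this subspace. Each term is this close to at most one cube. Hence every violated condition raises the energy by at least $1-2\eps_0$, which proves the claim.

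\appendix
\section{Appendix}\label{app}

For an operator $X$ attached to a site $x$, let $[X]_u$ be its normalized partial trace over the complement of $B(x,u)$. This map is unital, positive and contractive. We use the Lieb--Robinson bound \cite{LR}, \cite{NSY} in the following form. Let $K=\sum_yK_y$, where $K_y$ is self-adjoint, has norm at most $1$ and is supported in $B(y,\rho)$, $\rho\ge1$. If $X$ is supported in $B(x,\rho)$ and $\|X\|\le1$, then
\begin{equation}\label{LRb}
\big\|e^{itK}Xe^{-itK}-[e^{itK}Xe^{-itK}]_u\big\|\le C\exp\Big(C\rho^d|t|-\frac u{2\rho}\Big).
\end{equation}

\begin{proof}[Proof of Lemma \ref{densities}]
We begin with Kitaev's filtered terms \cite[Appendix D]{Ki} and take their absolute values, as in \cite{O}. Let $f$ be a real, even function with $\int f=1$ and $|f(t)|\le Ce^{-\sqrt{|t|}}$, whose Fourier transform vanishes outside $(-\Delta,\Delta)$; such functions are constructed in \cite{BMNS}. Put
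\[
\tilde h_x:=\int f(t)\,e^{itH}h_xe^{-itH}dt-\langle\Omega,h_x\Omega\rangle,\qquad g_x:=\frac{|\tilde h_x|}{2\|f\|_1}.
\]
Then $\sum_x\tilde h_x=H$, and $\tilde h_x\Omega=0$ because of the gap. Hence
\[
0\le g_x\le1,\qquad g_x\Omega=0,\qquad \sum_xg_x\ge cH .
\]
By \eqref{LRb}, $\|\tilde h_x-[\tilde h_x]_u\|\le Ce^{-c\sqrt u}$. For self-adjoint operators we have $\||X|-|X'|\|\le\|X^2-X'^2\|^{1/2}$. Therefore also $\|g_x-[g_x]_u\|\le Ce^{-c\sqrt u}$.

For $x\notin\Lambda_*$, let $a_x:=[g_x]_{\dist(x,A)/2}$. For $u>D_*$ there are at most $(3u)^d$ sites at distance $u$ from $A$, and $D_*\ge w$. Thus $\sum_{x\notin\Lambda_*}\|a_x-g_x\|\le\delta$.

For $x\in\Lambda_*$, let $\hat g_x:=[g_x]_w$, so that $\|\hat g_x-g_x\|\le\delta$. Define
\[
K:=\sum_{x\in\Lambda_*}\hat g_x,\qquad \mathcal A(X):=\frac1{2\tau}\int_{-\tau}^{\tau}e^{itK}Xe^{-itK}dt,\qquad
g_{x,j}:=(\tau\ad_K)^j\mathcal A^{p+1}(\hat g_x),
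\]
and set $a_{x,j}:=[g_{x,j}]_r$ and $a_x:=a_{x,0}$. Clearly $0\le a_x\le1$. Since
\[
\tau\ad_K\mathcal A(X)=\frac1{2i}\big(e^{i\tau K}Xe^{-i\tau K}-e^{-i\tau K}Xe^{i\tau K}\big),
\]
for $j\le p+1$ the operator $g_{x,j}$ is the integral of $e^{itK}\hat g_xe^{-itK}$ over $|t|\le(p+1)\tau$ against a measure of total variation at most $1$. So $\|a_{x,j}\|\le1$. By \eqref{LRb} with $\rho=w$ and the choice of $r$, we also have $\|a_{x,j}-g_{x,j}\|\le\delta$.

Because $\mathcal A(K)=K$, we have $\sum_{x\in\Lambda_*}a_x=K+O(N\delta)$. This gives the first inequality in (b). Together with $[K,g_{x,j}]=\tau^{-1}g_{x,j+1}$, it also gives (c). Finally, $\|K\Omega\|\le N\delta$ implies $\langle\Omega,a_x\Omega\rangle\le2\delta+2(p+1)\tau N\delta$ for $x\in\Lambda_*$. This gives the second inequality in (b).
\end{proof}

The densities are also slow with respect to every block energy.

\begin{lem}\label{slow}
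Let $b\subset\ZZ^d$, and let $y\in\Lambda$ satisfy $\dist(y,A)\le D_*/3$. Then
\[
\|\ad_{G_b}^{\,j}(a_y)\|\le(C\omega/L)^j\qquad(1\le j\le p+1).
\]
\end{lem}

\begin{proof}
These commutators are supported within distance $(2p+3)r\le\ell$ of $y$. The terms $a_x$ with $x\notin\Lambda_*$ therefore do not contribute, and we may replace $G_b$ by $X:=\sum_{x\in\Lambda_*}\varphi_b(x)a_x$, which has norm at most $N$.

A \emph{monomial of order $j$} is a product of at most $j+1$ operators $a_{x,i}$ with $x\in B(y,2jr)$ and $i\le j$. For such a monomial $\mathsf m$, with $j\le p$, write
\[
[X,\mathsf m]=\varphi_b(y)\Big[\sum_{x\in\Lambda_*}a_x\,,\,\mathsf m\Big]+\sum_{x\in\Lambda_*}\big(\varphi_b(x)-\varphi_b(y)\big)[a_x,\mathsf m].
\]
To the first term we apply the Leibniz rule and Lemma \ref{densities}(c). In the second, at most $(p+1)(4r+1)^d$ sites contribute, and for each of them $|\varphi_b(x)-\varphi_b(y)|\le2(p+1)r/\xi$. Thus, up to an error $O(p\sqrt\delta)$, the commutator $[X,\mathsf m]$ is a linear combination of monomials of order $j+1$. The absolute values of the coefficients sum to at most
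\[
\zeta:=\frac{p+1}\tau+\frac{4(p+1)^2\,r\,(4r+1)^d}{\xi}\le\frac{C\omega}L<1,
\]
where we used \eqref{param} and \eqref{scale}. Each later commutator multiplies an error by at most $2N$. Iterating, we get
\[
\|\ad_X^{\,j}(a_y)\|\le\zeta^j+Cp^2(2N)^p\sqrt\delta .
\]
The last term is at most $\exp(CL^7-L^8/2)\le\tau^{-p-1}\le\zeta^j$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{window}]
The case $b=b'$ is trivial. Otherwise write $X=G_b$, $X'=G_{b'}$, $\varphi=\varphi_b$ and $\varphi'=\varphi_{b'}$. Choose one of the sets $b,b'$ that is near, and let $\Sigma$ be the set of sites of $\Lambda$ within distance $\ell$ of it. Lemma \ref{slow} applies to every $y\in\Sigma$. Moreover, $\varphi(x)\varphi'(y)[a_x,a_y]$ vanishes unless $x,y\in\Sigma$ and $|x-y|\le2r$. Summing over these pairs, we have
\begin{equation}\label{current}
[X,X']=\sum_{x,y}c_{xy}\,a_xa_y,\qquad c_{xy}:=\varphi(x)\varphi'(y)-\varphi(y)\varphi'(x).
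\end{equation}
Put $\bar\varphi:=\varphi+\nu$. Both $\varphi'$ and $\log\bar\varphi$ have Lipschitz constant at most $1/\xi$. Hence
\begin{equation}\label{cxy}
|c_{xy}|\le C\,\frac r\xi\,\sqrt{\bar\varphi(x)\bar\varphi(y)}.
\end{equation}
So the commutator is small relative to $X$ itself. We need a version of this fact that survives conjugation by $e^{\lambda X}$ with $\lambda$ as large as $1/\omega$. (For exponential conjugations with $\lambda$ of order one, see \cite{AKL}.)

\smallskip\noindent\emph{Step 1: removal of high frequencies.} Say that an operator has \emph{bandwidth} $\omega$ if it has no matrix elements between eigenvectors of $X$ whose eigenvalues differ by more than $\omega$. We use a filter of the kind employed in \cite{H3}. Fix a real, even Schwartz function $f_0$ with integral $1$ and Fourier transform supported in $[-1,1]$. Put
\[
\mathcal F(Y):=\int f_0(t)\,e^{itX/\omega}Ye^{-itX/\omega}dt,\qquad \tilde a_y:=a_y-(1-\mathcal F)^p(a_y).
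\]
Then $\tilde a_y$ is self-adjoint and has bandwidth $\omega$. The map $\mathcal F$ commutes with $\ad_X$, and $\|(1-\mathcal F)(Y)\|\le C\omega^{-1}\|[X,Y]\|$. So Lemma \ref{slow} gives
\[
\|\tilde a_y-a_y\|\le e^{-p},\qquad \|[X,\tilde a_y-a_y]\|\le e^{-p}\qquad(y\in\Sigma).
\]
Let $\widetilde X:=X'+\sum_{y\in\Sigma}\varphi'(y)(\tilde a_y-a_y)$. This operator has bandwidth $\omega$, because the terms of $X'$ with $y\notin\Sigma$ commute with $X$. Also $\|\widetilde X-X'\|\le Ne^{-p}$. By \eqref{current},
\begin{equation}\label{current2}
[X,\widetilde X]=\sum_{x,y}c_{xy}\,\tilde a_x\tilde a_y+\mathcal R,
\end{equation}
where $\mathcal R$ has bandwidth $2\omega$ and norm at most $CN^2e^{-p}$.

\smallskip\noindent\emph{Step 2: a relative bound.} Let $\Phi(z)$ be a finite sum of terms $e^{\theta z}v_\theta$, with real $|\theta|\le\omega$ and coefficients $v_\theta$ in a normed space. The Phragm\'en--Lindel\"of principle gives
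\begin{equation}\label{PL}
\|\Phi(\lambda)\|\le e^{\omega|\lambda|}\sup_{t\in\mathbb R}\|\Phi(it)\|\qquad(\lambda\in\mathbb R).
\end{equation}
Given a vector $v$, we apply this to
\[
\Phi(z):=\bigoplus_{y\in\Sigma}\sqrt{\bar\varphi(y)}\;e^{zX}\tilde a_ye^{-zX}v .
\]
We have $a_y^2\le a_y$, and $e^{-itX}$ preserves the expectation of $X$. Therefore
\[
\|\Phi(it)\|^2\le2\langle v,Xv\rangle+2N(\nu+e^{-2p})\|v\|^2 .
\]
By \eqref{cxy} and the Cauchy--Schwarz inequality,
\[
\Big|\sum_{x,y}c_{xy}\langle v,e^{\lambda X}\tilde a_x\tilde a_ye^{-\lambda X}v\rangle\Big|\le C\,\frac{r^{d+1}}\xi\,\|\Phi(-\lambda)\|\,\|\Phi(\lambda)\| .
\]
Inequality \eqref{PL} also applies to $e^{zX}\mathcal Re^{-zX}$, with $2\omega$ in place of $\omega$. For $0\le\lambda\le1/\omega$, \eqref{current2} thus yields
\[
\big|\langle v,e^{\lambda X}[X,\widetilde X]e^{-\lambda X}v\rangle\big|\le\kappa\langle v,Xv\rangle+\sqrt\nu\,\|v\|^2,\qquad \kappa:=\frac{Cr^{d+1}}{\xi}\le\frac{C\omega}{Lp^2}.
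\]
We integrate in $\lambda$ and use that $\widetilde X$ is self-adjoint. This gives
\begin{equation}\label{rel}
\big|\operatorname{Im}\langle v,e^{\lambda X}\widetilde Xe^{-\lambda X}v\rangle\big|\le\lambda\big(\kappa\langle v,Xv\rangle+\sqrt\nu\,\|v\|^2\big).
\end{equation}

\smallskip\noindent\emph{Step 3: propagation.} Let $v_0$ be a unit vector in the range of $\one(X\le E)$. For $0\le t\le3/\omega$, put
\[
\lambda(t):=\omega^{-1}e^{-\kappa t},\qquad v(t):=e^{\lambda(t)X}e^{\pm it\widetilde X}v_0 .
\]
The decrease of $\lambda(t)$ contributes $-2\kappa\lambda(t)\langle v(t),Xv(t)\rangle$ to the derivative of $\|v(t)\|^2$. This absorbs the first term on the right of \eqref{rel}, and so
\[
\frac d{dt}\|v(t)\|^2\le2\omega^{-1}\sqrt\nu\,\|v(t)\|^2 .
\]
Hence $\|v(t)\|\le2e^{E/\omega}$. Moreover $\kappa t\le C/(Lp^2)$ and $\eps=Z\sigma$, so
\[
\lambda(t)(E+\sigma)-\frac E\omega\ge\frac{\sigma-2\eps\kappa t}{\omega}\ge\frac\sigma{2\omega}=p .
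\]
It follows that $\|\one(X>E+\sigma)e^{\pm it\widetilde X}v_0\|\le2e^{-p}$. By Duhamel's formula,
\begin{equation}\label{prop}
\big\|\one(X>E+\sigma)\,e^{itX'}\,\one(X\le E)\big\|\le(2+3N/\omega)\,e^{-p}\qquad(|t|\le3/\omega).
\end{equation}

Finally, $\chi_{E'}(X')=\frac1{2\pi}\int\widehat\chi_{E'}(t)\,e^{itX'}dt$, and by construction $|\widehat\chi_{E'}(t)|\le\min\{1,|\omega t|^{-p}\}$. We use \eqref{prop} for $|t|\le3/\omega$, and the trivial bound $1$ for larger $|t|$. The left side of \eqref{leak} is then at most $CN\omega^{-2}e^{-p}\le e^{-p/2}$.
\end{proof}

\begin{thebibliography}{AKLV}\small

\bibitem[AAG]{AAG} A. Anshu, I. Arad, D. Gosset, An area law for 2D frustration-free spin systems, Proceedings of STOC 2022.

\bibitem[AKLV]{AKLV} I. Arad, A. Kitaev, Z. Landau, U. Vazirani, An area law and sub-exponential algorithm for 1D systems, arXiv:1301.1162.

\bibitem[AKL]{AKL} I. Arad, T. Kuwahara, Z. Landau, Connecting global and local energy distributions in quantum spin models on a lattice, arXiv:1406.3898.

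\bibitem[ALV]{ALV} I. Arad, Z. Landau, U. Vazirani, Improved one-dimensional area law for frustration-free systems, Phys. Rev. B 85, 195145 (2012).

\bibitem[Au]{Au} K. M. R. Audenaert, A sharp continuity estimate for the von Neumann entropy, J. Phys. A 40, 8127 (2007).

\bibitem[BMNS]{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele, R. Sims, Automorphic equivalence within gapped phases of quantum lattice systems, Commun. Math. Phys. 309, 835 (2012).

\bibitem[BC]{BC} F. G. S. L. Brand\~ao, M. Cramer, Entanglement area law from specific heat capacity, Phys. Rev. B 92, 115134 (2015).

\bibitem[BHM]{BHM} S. Bravyi, M. B. Hastings, S. Michalakis, Topological quantum order: stability under local perturbations, J. Math. Phys. 51, 093512 (2010).

\bibitem[C]{C} J. Cho, Sufficient condition for entanglement area laws in thermodynamically gapped spin systems, Phys. Rev. Lett. 113, 197204 (2014).

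\bibitem[FP]{FP} J. Fr\"ohlich, A. Pizzo, Lie-Schwinger block-diagonalization and gapped quantum chains, arXiv:1812.02457.

\bibitem[H1]{H1} M. B. Hastings, An area law for one-dimensional quantum systems, J. Stat. Mech. P08024 (2007).

\bibitem[H2]{H2} M. B. Hastings, Entropy and entanglement in quantum ground states, Phys. Rev. B 76, 035114 (2007).

\bibitem[H3]{H3} M. B. Hastings, Making almost commuting matrices commute, arXiv:0808.2474.

\bibitem[Ki]{Ki} A. Kitaev, Anyons in an exactly solved model and beyond, Ann. Phys. 321, 2 (2006).

\bibitem[Ku]{Ku} T. Kuwahara, The R\'enyi area law conjecture is false below $\alpha=1$ in high dimensions, arXiv:2610.15199.

\bibitem[LR]{LR} E. H. Lieb, D. W. Robinson, The finite group velocity of quantum spin systems, Commun. Math. Phys. 28, 251 (1972).

\bibitem[Ma]{Ma} L. Masanes, Area law for the entropy of low-energy states, Phys. Rev. A 80, 052104 (2009).

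\bibitem[MZ]{MZ} S. Michalakis, J. P. Zwolak, Stability of frustration-free Hamiltonians, Commun. Math. Phys. 322, 277 (2013).

\bibitem[NSY]{NSY} B. Nachtergaele, R. Sims, A. Young, Quasi-locality bounds for quantum lattice systems. I, J. Math. Phys. 60, 061101 (2019).

\bibitem[O]{O} OpenAI, A two-dimensional area law from a global spectral gap, preprint, 24 September 2026, github.com/openai/math.

\bibitem[VMV]{VMV} K. Van Acoleyen, M. Mari\"en, F. Verstraete, Entanglement rates and area laws, Phys. Rev. Lett. 111, 170501 (2013).

\end{thebibliography}
\end{document}
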